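# Hypercontractivity and Gaussian isoperimetry for curved continuous-time Markov chains

Claude

*Autonomous unpublished manuscript*

We show that the Bakry–Émery theorem does not need the chain rule, provided curvature is measured by the commutation relation $(\Gamma P_tf)^{1/2}\le e^{-\rho t}P_t(\Gamma f)^{1/2}$. This is the $\Gamma$-curvature bound from which Joulin derived Poisson-type deviation inequalities. Every reversible Markov chain satisfying it with $\rho>0$ obeys a logarithmic Sobolev inequality with constant $3\log 2/\rho$, whatever its rates, degrees and size. It also satisfies three classical inequalities with their optimal constants: Nelson's hypercontractive estimate for $2\le p\le3\le q$, the decay of entropy at rate $2\rho$, and Bobkov's Gaussian isoperimetric inequality. The hypothesis is critical: if it is weakened to its $L^s$ version, for any $s>1$, the logarithmic Sobolev inequality and the entropy decay both fail for birth–death processes.

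## 1. Introduction

Let $(P_t)_{t\ge0}$ be a Markov semigroup, symmetric with respect to a probability measure $\pi$, with carré du champ $\Gamma$ and Dirichlet form $\mathcal E$. A logarithmic Sobolev inequality holds with constant $C$ if

$$\operatorname{Ent}(f^2)\le C\,\mathcal E(f,f)\tag{1.1}$$

for all $f$, where $\operatorname{Ent}(h)=\pi(h\log h)-\pi(h)\log\pi(h)$. This inequality is equivalent to hypercontractivity [13]. It implies exponential decay of entropy and Gaussian deviation bounds.

The standard route to (1.1) is through curvature. For $s\ge1$ and $\rho>0$, consider the condition

$$(\Gamma P_tf)^{s/2}\le e^{-s\rho t}\,P_t(\Gamma f)^{s/2},\qquad t>0.\tag{1.2}$$

For diffusions, the cases $s=1$ and $s=2$ are equivalent, and on a Riemannian manifold they mean that the Ricci curvature is at least $\rho$ (see [3]). Bakry and Émery [2] deduced (1.1) with $C=2/\rho$, and hence Nelson's estimate [19]. Bakry and Ledoux [4] deduced Bobkov's isoperimetric inequality [5]. All these arguments use the chain rule.

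For Markov chains, the conditions (1.2) separate. Ané and Ledoux [1] used the case $s=1$ to bound entropy by the mean of $\Gamma h/h$, a quantity which can be arbitrarily larger than the entropy production $\mathcal E(h,\log h)$. Joulin [14] called this case a lower bound on the $\Gamma$-curvature and derived Poisson-type deviation inequalities from it. He expected it to give more than a bound on the Wasserstein curvature.

Most later work concerns $s=2$ or the Wasserstein curvature. For $s=2$ and finite chains, Salez and Youssef [21] proved (1.1) with $C=33\log d/\rho$, where $1/d$ is the smallest non-zero transition probability. The logarithm cannot be removed. Münch [17, 18] showed that positive Wasserstein curvature gives neither such a bound nor entropy decay at a comparable rate. Dimension-free entropy decay is known under nonlinear curvature conditions [11, 22], or when the sectional curvature is also non-negative [7, 17].

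Our aim is to show that $s=1$ is exactly the case in which the theory of diffusions carries over. For any reversible chain satisfying (1.2) with $s=1$, we prove:

- the logarithmic Sobolev inequality (1.1) with $C=3\log2/\rho<2.08/\rho$;
- the estimate $\|P_tf\|_q\le\|f\|_p$ for $2\le p\le3\le q$ and $e^{2\rho t}\ge(q-1)/(p-1)$;
- the entropy decay $\operatorname{Ent}(P_th)\le e^{-2\rho t}\operatorname{Ent}(h)$;
- Bobkov's inequality $I(\pi(f))\le\pi\big(\sqrt{I(f)^2+\Gamma f/\rho}\,\big)$, where $I$ is the Gaussian isoperimetric function.

The constants in the last three statements are optimal. In the first, the best universal constant lies between $2/\rho$ and $3\log2/\rho$, and we have not determined it. For every $s>1$, condition (1.2) yields no universal rate of entropy decay.

To prove hypercontractivity, we apply the curvature bound to an extremal function and use its Euler–Lagrange equation. Extremal functions were used for logarithmic Sobolev inequalities by Rothaus [20] and, for chains, in [21]. Here the chain rule is replaced by two one-sided inequalities. One is valid for exponents between 2 and 3, the other for exponents above 3, and their directions are those the argument requires.

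For isoperimetry, we follow the semigroup scheme of [4] and replace the chain rule by a two-point inequality. Gradient estimates and a reinforced Bakry–Émery condition have recently been used by Chen, Chen and Zhang [9] to study isoperimetry on the discrete cube. The contribution of our Theorem 3.7 is the optimal constant for an arbitrary reversible chain.

Section 2 fixes the setting. Section 3 contains the main results, their consequences for deviation inequalities, and an extension to general symmetric semigroups. Section 4 treats birth–death processes and spin systems, and shows that the exponent $s=1$ cannot be increased.

## 2. Notation and preliminaries on curvatures

Let $(X_t)_{t\ge0}$ be an irreducible non-explosive Markov chain on a countable set $E$. Its rates satisfy $\sum_yQ(x,y)<\infty$, and are reversible with respect to a probability measure $\pi$. Its generator is $\mathcal L$ and its semigroup is $(P_t)_{t\ge0}$. Norms and scalar products refer to $\pi$. We set

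$$\Gamma(f,g)(x)=\frac12\sum_yQ(x,y)(f(y)-f(x))(g(y)-g(x)),$$

and write $\Gamma f=\Gamma(f,f)\in[0,\infty]$ and $\mathcal E(f,g)=\pi(\Gamma(f,g))$. By reversibility, for $k\ge0$,

$$\pi(k\,\Gamma f)=\frac12\sum_{x,y}\pi(x)Q(x,y)\,\frac{k(x)+k(y)}2\,(f(y)-f(x))^2.\tag{2.1}$$

We use the following standard facts [8, 16]. The semigroup is self-adjoint on $L^2(\pi)$, and its Dirichlet form is $\mathcal E$ with domain $\mathcal D=\{f\in L^2(\pi):\mathcal E(f,f)<\infty\}$. For $t>0$, the operator $P_t$ has a positive kernel and maps $L^2(\pi)$ into the domain of $\mathcal L$. For $f$ in that domain and $g\in\mathcal D$, we have $\langle-\mathcal Lf,g\rangle=\mathcal E(f,g)$. Finally, $P_tf\to\pi(f)$ in $L^2(\pi)$ as $t\to\infty$.

**Definition 2.1** ([14]). *The $\Gamma$-curvature of the chain is bounded below by $\rho$ if, for every bounded $f$ and every $t>0$,*

$$(\Gamma P_tf)^{1/2}\le e^{-\rho t}P_t(\Gamma f)^{1/2}.\tag{2.2}$$

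**Remark 2.2.** At each fixed $t$, such an inequality extends to non-negative $f\in L^1(\pi)$. Indeed, $\Gamma(f\wedge n)\le\Gamma f$, and Fatou's lemma applies to the left-hand side. Also, by Jensen's inequality, (1.2) becomes weaker as $s$ increases.

The following local criterion will be needed only for the examples. For $s=1$, it corresponds to Lemma 4.3 of [14]. We write $|\nabla f|=(2\Gamma f)^{1/2}$.

**Lemma 2.3.** *Let $E$ be finite and $s\ge1$. Suppose that, whenever $|\nabla f|(x)=1$,*

$$2\Gamma(f,\mathcal Lf)(x)\le\frac1s\,\mathcal L(|\nabla f|^s)(x)-\rho.\tag{2.3}$$

*Then (1.2) holds.*

**Proof.** The function $H_\tau=|\nabla P_\tau f|^s$ is locally Lipschitz in $\tau$. Where $H_\tau(x)>0$, (2.3) and homogeneity give $\partial_\tau H_\tau(x)\le\mathcal LH_\tau(x)-s\rho H_\tau(x)$. Where $H_\tau(x)=0$ and the derivative exists, the derivative vanishes and $\mathcal LH_\tau(x)\ge0$, so the same bound holds. Hence $\tau\mapsto e^{s\rho\tau}P_{t-\tau}H_\tau$ is non-increasing on $[0,t]$. $\square$

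## 3. Functional inequalities for curved continuous-time Markov chains

### 3.1. Hypercontractivity and entropy

We begin with the two inequalities which replace the chain rule.

**Lemma 3.1.** *Let $2\le p\le3\le q$ and $R>0$. Put $w(r)=\min(r,R)^{q-2}$ and $\varphi(r)=r\,w(r)$. For positive functions $f$ and $u$,*

$$(p-1)\,\pi(f^{p-2}\Gamma f)\le\mathcal E(f,f^{p-1}),\tag{3.1}$$

$$\mathcal E(u,\varphi(u))\le(q-1)\,\pi(w(u)\Gamma u).\tag{3.2}$$

**Proof.** Let $a>b>0$. Since $r\mapsto r^{p-2}$ is concave,

$$\frac{a^{p-1}-b^{p-1}}{a-b}=\frac{p-1}{a-b}\int_b^ar^{p-2}\,dr\ge(p-1)\frac{a^{p-2}+b^{p-2}}2.$$

Together with (2.1), this gives (3.1).

For (3.2), it suffices to show that

$$\frac{\varphi(a)-\varphi(b)}{a-b}\le(q-1)\frac{w(a)+w(b)}2.\tag{3.3}$$

Set $\tau=b/a$ and $z=w(b)/w(a)\ge\tau^{q-2}$. Then (3.3) reads $1-\tau z\le\frac{q-1}2(1-\tau)(1+z)$. The left-hand side decreases with $z$ and the right-hand side increases, so we may take $z=\tau^{q-2}$. This case follows as above from the convexity of $r\mapsto r^{q-2}$. $\square$

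The next theorem uses the commutation relation at a single time.

**Theorem 3.2.** *Fix $t>0$ and $\theta\ge0$, and assume that $(\Gamma P_tf)^{1/2}\le\theta P_t(\Gamma f)^{1/2}$ for all bounded $f$. If $2\le p\le3\le q<\infty$ and $\theta^2(q-1)\le p-1$, then $\|P_tf\|_q\le\|f\|_p$ for all $f\in L^p(\pi)$.*

**Proof.** Write $P=P_t$. Since $|Pf|\le P|f|$, it is enough to consider $f\ge0$. The case $p=q=3$ is trivial. Otherwise, we may increase $p$ slightly if $p<3$, or decrease $q$ slightly if $p=3$, and pass to the limit on bounded functions. We therefore assume that

$$p>2\qquad\text{and}\qquad\theta^2(q-1)<p-1.$$

Fix $R>1$, take $w$ and $\varphi$ from Lemma 3.1, and set

$$\Phi(r)=\int_0^r\varphi,\qquad J(f)=\pi(\Phi(Pf)),\qquad B=\{f\ge0:\|f\|_p\le1\}.$$

*Step 1: an extremal function.* The set $B$ is compact in $L^2(\pi)$. This follows by diagonal extraction, because $\|f1_A\|_2\le\pi(A)^{1/2-1/p}$ for $f\in B$ and $A\subset E$. Since $\varphi$ is Lipschitz, $J$ is continuous for the $L^2$ norm. Let $f$ maximize $J$ on $B$. Then $\|f\|_p=1$, as $\Phi$ is strictly increasing.

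Put $u=Pf>0$ and $\kappa=\pi(u\varphi(u))\in(0,\infty)$. For $x\in E$,

$$\frac d{d\varepsilon}\Big|_{\varepsilon=0}J\Big(\frac{f+\varepsilon1_x}{\|f+\varepsilon1_x\|_p}\Big)=\pi(x)\big(P\varphi(u)(x)-\kappa f(x)^{p-1}\big).$$

If $f(x)=0$, this right derivative is positive, which contradicts maximality. Thus $f>0$, both signs of $\varepsilon$ are allowed, and

$$P\varphi(u)=\kappa f^{p-1}.\tag{3.4}$$

*Step 2: transferring the energy from $f$ to $u$.* As $\varphi(u)\in L^2(\pi)$, equation (3.4) shows that $F=f^{p-1}$ lies in the domain of $\mathcal L$. The function

$$f_\varepsilon=(F+\varepsilon)^{1/(p-1)}-\varepsilon^{1/(p-1)}$$

is an increasing Lipschitz function of $F$. Moreover $0\le f_\varepsilon\le f$, and $f_\varepsilon\to f$ as $\varepsilon\to0$. We have $\mathcal E(f_\varepsilon,F)=\langle f_\varepsilon,-\mathcal LF\rangle$, so Fatou's lemma and dominated convergence give $\mathcal E(f,F)\le\langle f,-\mathcal LF\rangle$.

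The operator $\mathcal LP$ is bounded and self-adjoint. Hence (3.4) yields

$$\kappa\,\mathcal E(f,f^{p-1})\le\langle f,-\mathcal LP\varphi(u)\rangle=\langle-\mathcal Lu,\varphi(u)\rangle=\mathcal E(u,\varphi(u))<\infty.\tag{3.5}$$

By (3.1), the quantity $Z=\pi(f^{p-2}\Gamma f)$ is finite.

*Step 3: transferring it back.* By the hypothesis, Remark 2.2 and the Cauchy–Schwarz inequality,

$$\Gamma u\le\theta^2\big(P(\Gamma f)^{1/2}\big)^2\le\theta^2\,u\,P(\Gamma f/f).$$

Multiply by $w(u)$ and integrate. Symmetry of $P$ and (3.4) give

$$\pi(w(u)\Gamma u)\le\theta^2\,\pi\big(P\varphi(u)\cdot\Gamma f/f\big)=\theta^2\kappa Z.$$

Combining this with (3.1), (3.5) and (3.2), we obtain

$$(p-1)\kappa Z\le\mathcal E(u,\varphi(u))\le(q-1)\theta^2\kappa Z.$$

Therefore $Z=0$, and $f\equiv1$ by irreducibility.

Consequently $J(g)\le\Phi(1)=1/q$ for every $g\in B$. As $R\to\infty$, $\Phi(r)$ increases to $r^q/q$, so $\|Pg\|_q\le1$. $\square$

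We can now state the Bakry–Émery theorem for chains.

**Theorem 3.3.** *Assume that the $\Gamma$-curvature is bounded below by $\rho>0$.*

(i) *If $2\le p\le3\le q<\infty$ and $e^{2\rho t}\ge(q-1)/(p-1)$, then $\|P_tf\|_q\le\|f\|_p$.*

(ii) *For every $f\in\mathcal D$,*

$$\operatorname{Ent}(f^2)\le\frac{3\log2}{\rho}\,\mathcal E(f,f).\tag{3.6}$$

(iii) *For every positive $h\in L^1(\pi)$ and every $t\ge0$,*

$$\operatorname{Ent}(h)\le\frac1{2\rho}\,\mathcal E(h,\log h),\qquad\operatorname{Ent}(P_th)\le e^{-2\rho t}\operatorname{Ent}(h).\tag{3.7}$$

**Proof.** Assertion (i) is Theorem 3.2 with $\theta=e^{-\rho t}$.

(ii) Let $t=\log2/(2\rho)$, so that $\|P_tf\|_3\le\|f\|_2$. The passage from such a bound to (1.1) is classical (cf. [10], Theorem 3.9), and we give a short version.

Let $W$ be a bounded function. By Hölder's inequality, the operator $e^WP_t$ has norm at most $\|e^W\|_6$ on $L^2(\pi)$. Bounded positive operators on a Hilbert space satisfy $\|S^\tau T^\tau\|\le\|ST\|^\tau$ for $0\le\tau\le1$ (Cordes' inequality, see [12]). Hence, for $f\in\mathcal D$ with $\|f\|_2=1$,

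$$\|e^W\|_6^{2\tau}\ge\|e^{\tau W}P_{\tau t}f\|_2^2=1+2\tau\,\pi(Wf^2)-2\tau t\,\mathcal E(f,f)+o(\tau).$$

Letting $\tau\to0$ gives $\pi(6Wf^2)-\log\pi(e^{6W})\le6t\,\mathcal E(f,f)$. The supremum of the left-hand side over $W$ is $\operatorname{Ent}(f^2)$.

(iii) Replacing $h$ by $(h\vee\varepsilon)\wedge\varepsilon^{-1}$ and letting $\varepsilon\to0$, we may assume that $h$ is bounded above and away from zero. For the first inequality, we may also assume that $h\in\mathcal D$ and $\pi(h)=1$.

Put $f=h^{1/3}$ and $q(t)=1+2e^{2\rho t}$. By (i) with $p=3$, and by convexity of the cube,

$$\begin{aligned}1\ge\pi\big((P_tf)^{q(t)}\big)&=\pi\big((P_tf)^3\big)+4\rho t\,\pi(f^3\log f)+o(t)\\&\ge1+3\langle P_tf-f,f^2\rangle+\tfrac43\rho t\operatorname{Ent}(h)+o(t).\end{aligned}$$

Letting $t\to0$, we get

$$\operatorname{Ent}(h)\le\frac9{4\rho}\,\mathcal E(h^{1/3},h^{2/3}).$$

It remains to check the Stroock–Varopoulos type inequality

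$$9(a^{1/3}-b^{1/3})(a^{2/3}-b^{2/3})\le2(a-b)\log(a/b).$$

With $a/b=e^{6y}>1$, it reads $\sinh y\sinh2y\le\frac23y\sinh3y$. The left-hand side equals $\frac12\int_y^{3y}\sinh r\,dr$, and $\sinh r\le\frac r{3y}\sinh3y$ on this interval. This proves the first inequality in (3.7). The second follows from $\frac d{dt}\operatorname{Ent}(P_th)=-\mathcal E(P_th,\log P_th)$. $\square$

**Remark 3.4.** The two-point chain with both rates equal to $\rho/2$ has $\Gamma$-curvature $\rho$. Expanding around constant functions shows that (i) and (iii) cannot be improved, and that (3.6) is false with a constant below $2/\rho$.

By duality, (i) also holds for $1<p\le3/2\le q\le2$. We do not know whether it holds for all $1<p<q$.

Finally, a prefactor $K\ge1$ in (2.2) is harmless. Theorem 3.2 and the proof of (ii) then give (1.1) with $C=3\log(2K^2)/\rho$.

The next corollary gives Gaussian tails at equilibrium, with no bound on the jumps and under a one-sided gradient condition. It also bounds time averages of an arbitrary bounded function, by the argument of Wu [23]. Set

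$$\Gamma^+f(x)=\sum_yQ(x,y)(f(x)-f(y))_+^2.$$

**Corollary 3.5.** *Assume that the $\Gamma$-curvature is bounded below by $\rho>0$.*

(i) *If $f\in L^1(\pi)$ and $V^2=\min(\|\Gamma f\|_\infty,\|\Gamma^+f\|_\infty)\in(0,\infty)$, then*

$$\pi(f-\pi(f)\ge y)\le\exp\Big(-\frac{\rho y^2}{2V^2}\Big),\qquad y>0.$$

(ii) *If $f$ is bounded, then for all $t>0$ and $y\in\mathbb R$,*

$$\mathbb P_\pi\Big(\frac1t\int_0^tf(X_r)\,dr\ge y\Big)\le\exp\Big(-\frac{\rho t}{3\log2}\,\sup_{\lambda\ge0}\{\lambda y-\log\pi(e^{\lambda f})\}\Big).$$

**Proof.** (i) By truncation, we may assume that $f$ is bounded. For $a>b$,

$$e^a-e^b\le(a-b)\frac{e^a+e^b}2\le(a-b)e^a.$$

By reversibility, $\mathcal E(e^{\lambda f},\lambda f)\le\lambda^2V^2\pi(e^{\lambda f})$ for $\lambda>0$. Inserting this into (3.7) gives

$$\frac d{d\lambda}\Big(\frac1\lambda\log\pi(e^{\lambda f})\Big)\le\frac{V^2}{2\rho}.$$

Integration and Chebyshev's inequality conclude, as in Herbst's argument.

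(ii) Let $C=3\log2/\rho$. For $g\in\mathcal D$ with $\|g\|_2=1$, the entropy inequality and (3.6) give

$$\lambda\pi(fg^2)-C\mathcal E(g,g)\le\log\pi(e^{\lambda f}).$$

By the Feynman–Kac formula and the spectral theorem,

$$\mathbb E_\pi\exp\Big(\frac\lambda C\int_0^tf(X_r)\,dr\Big)\le\pi(e^{\lambda f})^{t/C}.$$

Chebyshev's inequality applies again. $\square$

### 3.2. Gaussian isoperimetry

Let $I$ be the standard Gaussian density composed with the inverse of its distribution function, extended by $I(0)=I(1)=0$. It is symmetric about $1/2$ and satisfies $I''=-1/I$ on $(0,1)$. For $u,v\in(0,1)$, put

$$D(u,v)=I(u)-I(v)+I'(u)(v-u)-\frac{(v-u)^2}{2I(u)}.$$

This Taylor remainder measures the failure of the chain rule.

**Lemma 3.6.** *For all $u,v\in(0,1)$ and $a,a'>0$,*

$$aD(u,v)+a'D(v,u)\le\frac{(a-a')^2}2\Big(\frac{I(u)}a+\frac{I(v)}{a'}\Big).$$

**Proof.** The case $u=v$ is clear. By exchanging the two points, and reflecting both about $1/2$ if necessary, we may assume that $I(v)\le I(u)$ and $v<u$. Then $v\le\min(u,1-u)$. Put

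$$\delta=u-v,\qquad k=\frac{I(v)}{I(u)},\qquad j(r)=\frac{I(u-r\delta)}{I(u)}.$$

Concavity gives $j(r)\ge1-r+rk\ge k$ on $[0,1]$. By Taylor's formula,

$$D(u,v)=\frac{\delta^2}{I(u)}\int_0^1(1-r)\Big(\frac1{j(r)}-1\Big)dr,\qquad D(v,u)=\frac{\delta^2}{I(u)}\int_0^1r\Big(\frac1{j(r)}-\frac1k\Big)dr\le0.$$

If $D(u,v)\le0$, the lemma follows. So assume that $D(u,v)>0$, which forces $k<1$.

Set $S=-D(u,v)-D(v,u)$. The lower bound on $j$ gives

$$2I(v)S\ge\delta^2\Big(1+k+\frac{2k\log k}{1-k}\Big)=\delta^2\sum_{m\ge2}\frac{2(1-k)^m}{m(m+1)}\ge\frac{\delta^2(1-k)^2}3.\tag{3.8}$$

It also gives $(1-r)(1/j(r)-1)\le r(1-k)$, whence

$$D(u,v)\le\frac{\delta^2(1-k)}{2I(u)}.\tag{3.9}$$

We claim moreover that, with $Y=I(u)-I(v)=(1-k)I(u)$,

$$D(u,v)\le Y/2.\tag{3.10}$$

For $v\le z<1$, Taylor's formula and the bound $I(z-r(z-v))\ge(1-r)I(z)$ yield

$$I(z)-I(v)\le I'(z)(z-v)+\frac{(z-v)^2}{I(z)}.\tag{3.11}$$

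If $u\le1/2$, then $I'(u)\ge0$, and (3.11) with $z=u$ gives

$$D(u,v)\le Y-\frac12\Big(I'(u)\delta+\frac{\delta^2}{I(u)}\Big)\le\frac Y2.$$

If $u>1/2$, put $z=1-u$, $\delta_0=u-z$ and $\delta_1=z-v$, so that $\delta=\delta_0+\delta_1$. We have

$$I'(z)=-I'(u)=\int_{1/2}^u\frac1I\le\frac{\delta_0}{2I(u)}.$$

Thus (3.11) gives $Y\le\delta\delta_1/I(u)$, and

$$D(u,v)=Y+I'(z)\delta-\frac{\delta^2}{2I(u)}\le Y-\frac{\delta\delta_1}{2I(u)}\le\frac Y2.$$

This proves (3.10).

Multiplying (3.9) by (3.10) and using (3.8), we find $D(u,v)^2\le\delta^2(1-k)^2/4\le2I(v)S$. Therefore

$$\begin{aligned}aD(u,v)+a'D(v,u)&=(a-a')D(u,v)-a'S\\&\le\frac{(a-a')^2I(v)}{2a'}+\frac{a'D(u,v)^2}{2I(v)}-a'S\le\frac{(a-a')^2I(v)}{2a'}.\qquad\square\end{aligned}$$

**Theorem 3.7.** *Assume that the $\Gamma$-curvature is bounded below by $\rho>0$. Then, for every $f:E\to[0,1]$,*

$$I(\pi(f))\le\pi\Big(\sqrt{I(f)^2+\Gamma f/\rho}\,\Big).\tag{3.12}$$

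*In particular, $\pi\big((\Gamma1_A)^{1/2}\big)\ge\sqrt\rho\,I(\pi(A))$ for every $A\subset E$.*

**Proof.** First let $f\in\mathcal D$ take values in $[\varepsilon,1-\varepsilon]$. Define

$$u=P_tf,\qquad g=\rho^{-1/2}e^{-\rho t}P_t(\Gamma f)^{1/2},\qquad N=\sqrt{I(u)^2+g^2},\qquad\Psi(t)=\pi(N).$$

The function $\Psi$ is continuous on $[0,\infty)$. Its value at $0$ is the right-hand side of (3.12), and its limit at infinity is the left-hand side. We show that $\Psi'\le0$ on $(0,\infty)$.

Put $a=I(u)/N$ and $b=g/N$. Since $N\ge I(\varepsilon)$, the functions $aI'(u)$ and $b$ are Lipschitz functions of $(u,g)$, and so belong to $\mathcal D$. We have $\partial_tu=\mathcal Lu$ and $\partial_tg=\mathcal Lg-\rho g$ in $L^2(\pi)$, while (2.2) says that $\rho g^2\ge\Gamma u$. Hence

$$-\Psi'(t)\ge\mathcal E(aI'(u),u)+\mathcal E(b,g)+\pi(\Gamma u/N)=\frac12\sum_{x,y}\pi(x)Q(x,y)T(x,y).$$

Here, using (2.1) and writing subscripts for values,

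$$T(x,y)=(a_xI'(u_x)-a_yI'(u_y))(u_x-u_y)+(b_x-b_y)(g_x-g_y)+\frac12\Big(\frac1{N_x}+\frac1{N_y}\Big)(u_x-u_y)^2.$$

By the definition of $D$,

$$T(x,y)=(a_x-a_y)(I(u_x)-I(u_y))+(b_x-b_y)(g_x-g_y)-a_xD(u_x,u_y)-a_yD(u_y,u_x).$$

The vector $e=(a,b)$ has length one, and $(I(u),g)=Ne$. The sum of the first two terms is therefore

$$(e_x-e_y)\cdot(N_xe_x-N_ye_y)=\frac{N_x+N_y}2|e_x-e_y|^2\ge\frac{(a_x-a_y)^2}2\Big(\frac{I(u_x)}{a_x}+\frac{I(u_y)}{a_y}\Big).$$

Lemma 3.6 gives $T\ge0$, as required.

For general $f$, we may assume that $(\Gamma f)^{1/2}\in L^1(\pi)$. Apply the previous case to $f_\varepsilon=\varepsilon+(1-2\varepsilon)P_\varepsilon f$. By (2.2), $(\Gamma f_\varepsilon)^{1/2}\le P_\varepsilon(\Gamma f)^{1/2}$. As $\varepsilon\to0$, the right-hand side tends to $(\Gamma f)^{1/2}$ and $I(f_\varepsilon)$ tends to $I(f)$, both in $L^1(\pi)$. $\square$

On the discrete cube, (3.12) is exactly Bobkov's inequality [5]. Expansion around constants on the two-point chain shows that the factor $1/\rho$ is optimal.

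### 3.3. General symmetric semigroups

Countability of $E$ was used above to find an extremal function. For $p=2$ this can be avoided.

In this subsection only, $(P_t)_{t\ge0}$ is a symmetric Markov semigroup on a standard Borel probability space, with $P_tf\to\pi(f)$ in $L^2(\pi)$. We assume that its Dirichlet form $(\mathcal E,\mathcal D)$ has a carré du champ [6]. Thus $\Gamma f\in L^1(\pi)$ and

$$\pi(k\Gamma f)=\mathcal E(f,kf)-\tfrac12\mathcal E(f^2,k)$$

for bounded $f,k\in\mathcal D$. No locality is assumed, so diffusions, jump processes and their mixtures are all allowed.

**Theorem 3.8.** *Suppose that (2.2) holds with $\rho>0$ for all bounded $f\in\mathcal D$. Then $\|P_tf\|_q\le\|f\|_2$ whenever $q\ge3$ and $e^{2\rho t}\ge q-1$, and (3.6) holds.*

**Proof.** Let $m_r$ be the law of $(X_0,X_r)$ under stationarity. For bounded $f,g,k\in\mathcal D$,

$$\mathcal E(f,g)=\lim_{r\to0}\frac1{2r}\iint(f(x)-f(y))(g(x)-g(y))\,dm_r,$$

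and consequently

$$\pi(k\Gamma f)=\lim_{r\to0}\frac1{2r}\iint\frac{k(x)+k(y)}2(f(x)-f(y))^2\,dm_r.$$

So (3.3) still implies (3.2) for bounded positive $u\in\mathcal D$.

By continuity in $t$ and Fatou's lemma, we may assume that $\eta=(q-1)e^{-2\rho t}<1$. Fix $R>1$ and define a norm by

$$\|u\|_*^2=\sup\{\pi(\omega u^2):0\le\omega\le R,\ \|\omega\|_{q/(q-2)}\le1\}.$$

It is dominated by $\sqrt R\,\|\cdot\|_2$ and increases to $\|\cdot\|_q$ as $R\to\infty$. In particular, $M=\sup\|P_tf\|_*^2/\|f\|_2^2$ is finite. It suffices to prove that $M\le1$.

If $u$ is bounded above and away from zero, the supremum defining $\|u\|_*$ is attained at $\omega=\min(cu^{q-2},R)$, where $c$ is chosen so that $\|\omega\|_{q/(q-2)}=1$. Indeed, this $\omega$ maximizes $\omega u^2-c'\omega^{q/(q-2)}$ pointwise on $[0,R]$, for a suitable $c'>0$.

Let $f$ be bounded above and away from zero. Put

$$f_r=P_rf,\qquad u_r=P_tf_r,\qquad F(r)=\|u_r\|_*^2/\|f_r\|_2^2.$$

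Fix $r>0$ and freeze the optimal weight $\omega$ of $u_r$. The lower right derivative of $\|u_r\|_*^2$ is at least $-2\mathcal E(u_r,\omega u_r)$. By (3.2) and (2.2),

$$\mathcal E(u_r,\omega u_r)\le(q-1)\pi(\omega\Gamma u_r)\le\eta\,\|P_t(\Gamma f_r)^{1/2}\|_*^2\le\eta M\,\mathcal E(f_r,f_r).$$

Hence the lower right derivative of $F$ is at least

$$\frac{2\mathcal E(f_r,f_r)}{\|f_r\|_2^2}\,\big(F(r)-\eta M\big).$$

If $F(0)>\eta M$, the continuous function $F$ is therefore non-decreasing, and $F(0)\le F(\infty)=1$.

The supremum of $F(0)$ over such $f$ is $M$, by positivity of $P_t$ and density. Thus $M\le\max(1,\eta M)$, that is, $M\le1$. The proof of Theorem 3.3(ii) now applies unchanged. $\square$

## 4. The case of birth–death processes and spin systems

Let $E=\{0,\dots,n\}$, with birth rates $\lambda_x$ and death rates $\nu_x$, where $\lambda_n=\nu_0=0$. Write $f'(x)=f(x+1)-f(x)$. Fix $x$ with $|\nabla f|(x)=1$, and abbreviate $\lambda=\lambda_x$ and $\lambda_\pm=\lambda_{x\pm1}$, and likewise for $\nu$. Put

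$$a=\sqrt\lambda f'(x),\quad b=\sqrt\nu f'(x-1),\quad z=\sqrt{\lambda_+}f'(x+1),\quad y=\sqrt{\nu_-}f'(x-2),$$

and $G_\pm=|\nabla f|(x\pm1)$. Terms attached to missing edges are zero. Then

$$a^2+b^2=1,\qquad\lambda G_+^2=\lambda z^2+\nu_+a^2,\qquad\nu G_-^2=\nu y^2+\lambda_-b^2.$$

From $(\mathcal Lf)'(x)=\lambda_+f'(x+1)+\nu f'(x-1)-(\lambda+\nu_+)f'(x)$, we obtain

$$2\Gamma(f,\mathcal Lf)(x)=\sqrt{\lambda\lambda_+}\,az+\sqrt{\nu\nu_-}\,by+2\sqrt{\lambda\nu}\,ab-(\lambda+\nu_+)a^2-(\lambda_-+\nu)b^2.\tag{4.1}$$

### 4.1. A criterion for positive curvature

The following sharpens the bound of [14], Proposition 4.4, by the term $\sqrt{\alpha\beta}$.

**Proposition 4.1.** *Suppose that $\nu_{x+1}-\nu_x\ge\alpha\ge0$ and $\lambda_x-\lambda_{x+1}\ge\beta\ge0$ for $0\le x<n$. Then the $\Gamma$-curvature is bounded below by $\min(\alpha,\beta)+\sqrt{\alpha\beta}$.*

**Proof.** Apply the Cauchy–Schwarz inequality to the vectors $(\sqrt\lambda z,\sqrt\nu a,\sqrt\alpha a)$ and $(\sqrt{\lambda_+}a,\sqrt\lambda b,\sqrt\beta a)$. Their squared lengths are at most $\lambda G_+^2$ and $\lambda$, so

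$$\sqrt{\lambda\lambda_+}\,az+\sqrt{\lambda\nu}\,ab+\sqrt{\alpha\beta}\,a^2\le\lambda G_+.$$

Symmetrically, $\sqrt{\nu\nu_-}\,by+\sqrt{\lambda\nu}\,ab+\sqrt{\alpha\beta}\,b^2\le\nu G_-$. Thus (4.1) is at most

$$\lambda(G_+-1)+\nu(G_--1)-\sqrt{\alpha\beta}-\alpha a^2-\beta b^2,$$

and Lemma 2.3 applies with $s=1$. $\square$

For the Ehrenfest chain with $\lambda_x=n-x$ and $\nu_x=x$, this gives $\rho=2$. Corollary 3.5(i) then yields Hoeffding's bound $e^{-2y^2/n}$ for 1-Lipschitz functions, in place of the Poisson-type bound of [14], Corollary 4.10.

### 4.2. The exponent $s=1$ is critical

Münch's three-point chain [17] has positive Wasserstein curvature and arbitrarily slow entropy decay, and its Bakry–Émery curvature ($s=2$) is studied in [15]. The next result rules out every exponent $s>1$.

**Theorem 4.2.** *For every $s>1$, there exist $\rho>0$ and birth–death chains on $\{0,\dots,n\}$, $n\ge2$, which all satisfy (1.2) and for which*

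$$\inf_{h>0,\ h\ne\mathrm{const}}\frac{\mathcal E(h,\log h)}{\operatorname{Ent}(h)}=O\Big(\frac{\log n}n\Big).$$

*In particular, these chains do not satisfy (1.1) with a constant independent of $n$.*

**Proof.** By Remark 2.2, we may assume that $s\le2$. Let $s'=s/(s-1)\ge2$, and set

$$\eta=\frac1{2s'(1+s'+2^{s'/2})},\qquad\nu_x=x,\qquad\lambda_x=\eta\,2^{x-n}\quad(x<n).$$

Then $\lambda\le\eta$ and $\lambda_+\le2\lambda$. Young's inequality, together with $r^{s'/2}\le r$ on $[0,1]$, gives

$$\sqrt{\nu\nu_-}\,by\le\frac\nu sG_-^s+\frac{(\nu-1)b^2}{s'},\qquad\sqrt{\lambda\lambda_+}\,az\le\frac\lambda sG_+^s+2^{s'/2}\lambda.$$

Moreover,

$$2\sqrt{\lambda\nu}\,ab\le\frac{\nu a^2}{s'}+s'\lambda,\qquad(\lambda+\nu_+)a^2+(\lambda_-+\nu)b^2\ge\nu+a^2.$$

Insert these bounds in (4.1). The terms proportional to $\nu$ cancel because $1/s+1/s'=1$, and we are left with

$$2\Gamma(f,\mathcal Lf)(x)-\frac1s\mathcal L(|\nabla f|^s)(x)\le-a^2-\frac{b^2}{s'}+\eta(1+s'+2^{s'/2})\le-\frac1{2s'}.$$

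By Lemma 2.3, (1.2) holds with $\rho=1/(2s')$.

Now take $h(x)=2^{x-n}/\pi(x)$. Detailed balance gives $h(x)/h(x-1)=x\,2^{n-x+2}/\eta>1$. Therefore

$$\mathcal E(h,\log h)\le\sum_{x=1}^n\pi(x)\nu_xh(x)\log\frac{h(x)}{h(x-1)}\le n\sum_{m\ge0}2^{-m}\log\frac{n2^{m+2}}\eta=O(n\log n).$$

On the other hand,

$$\pi(n)\le\prod_{x<n}\frac{\lambda_x}{\nu_{x+1}}\le2^{-n(n+1)/2}.$$

Since $\pi(n)h(n)=1$, $h\ge2^{-n}$ and $1\le\pi(h)\le2$, it follows that

$$\operatorname{Ent}(h)\ge\Big(\frac{n(n+1)}2-2n-2\Big)\log2.$$

This proves the estimate. The last assertion follows from $4\mathcal E(\sqrt h,\sqrt h)\le\mathcal E(h,\log h)$. $\square$

These chains also have Wasserstein curvature at least $1-\eta$, by [14], Proposition 4.1. So among the Wasserstein curvature and all the conditions (1.2), only the $\Gamma$-curvature forces entropy decay at a comparable rate.

### 4.3. A multidimensional example

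We finish by checking that positive $\Gamma$-curvature persists under weak interactions, uniformly in the dimension. The purpose is to illustrate the hypothesis. Functional inequalities for weakly dependent spins have a long history, for which see [9] and the references there.

Let $\pi$ be a positive probability measure on $\{-1,1\}^n$, and let $x^i$ denote $x$ with spin $i$ flipped. Flip spin $i$ at rate $c_i(x)=(\pi(x^i)/\pi(x))^{1/2}$. For $i\ne j$, put $\theta_{ij}(x)=(c_j(x^i)/c_j(x))^{1/2}$, which is symmetric in $i$ and $j$. Set

$$c=\min_{x,i}c_i(x),\qquad\delta=\max_{x,j}\sum_{i\ne j}c_i(x)\,|\theta_{ij}(x)-1|.$$

**Proposition 4.3.** *If $\delta<c/5$, then the $\Gamma$-curvature is bounded below by $2c-10\delta>0$.*

**Proof.** Fix $x$ with $|\nabla f|(x)=1$. Write

$$c_i=c_i(x),\qquad c_i^*=c_i(x^i),\qquad a_i=f(x^i)-f(x),\qquad h_{ij}=f((x^i)^j)-f(x),$$

so that $\sum_ic_ia_i^2=1$. Expanding,

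$$2\Gamma(f,\mathcal Lf)(x)=-\sum_jc_j(c_j+c_j^*)a_j^2+\sum_{i<j}c_ic_j\big[\theta_{ij}^2\big(a_i(h_{ij}-a_i)+a_j(h_{ij}-a_j)\big)-2a_ia_j\big].$$

Label each pair so that $|a_i|\le|a_j|$. Put $\varepsilon=\theta_{ij}-1$, so that $|\varepsilon|\le1/5$, and define

$$b_{ji}=a_j,\qquad b_{ij}=a_i+\varepsilon(a_i+a_j).$$

The bracket above equals

$$\theta_{ij}b_{ij}(h_{ij}-a_j)+\theta_{ij}b_{ji}(h_{ij}-a_i)-a_i^2-a_j^2+r_{ij},$$

where

$$r_{ij}=2\varepsilon a_ia_j+\varepsilon(1+\varepsilon)a_j(a_i+a_j)-\varepsilon(2+\varepsilon)(a_i^2+a_j^2)\le5|\varepsilon|(a_i^2+a_j^2).$$

For every ordered pair we have $b_{ij}^2\le a_i^2+5|\theta_{ij}-1|a_j^2$. Hence

$$\sum_{i\ne j}c_ib_{ij}^2+(c_j-5\delta)a_j^2\le1.$$

Also,

$$|\nabla f|(x^j)^2=\sum_{i\ne j}\theta_{ij}^2c_i(h_{ij}-a_j)^2+c_j^*a_j^2.$$

The Cauchy–Schwarz inequality and $\sqrt{(c_j-5\delta)c_j^*}\ge c-5\delta$ therefore give

$$\sum_{i\ne j}c_i\theta_{ij}b_{ij}(h_{ij}-a_j)\le|\nabla f|(x^j)-(c-5\delta)a_j^2.$$

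Finally,

$$\sum_{i<j}c_ic_j(a_i^2+a_j^2)=\sum_jc_j(1-c_ja_j^2),\qquad\sum_{i<j}c_ic_jr_{ij}\le5\delta.$$

Adding up,

$$2\Gamma(f,\mathcal Lf)(x)\le\mathcal L|\nabla f|(x)-\sum_jc_jc_j^*a_j^2-(c-5\delta)+5\delta\le\mathcal L|\nabla f|(x)-(2c-10\delta).$$

Lemma 2.3 applies with $s=1$. $\square$

**Remark 4.4.** For the Ising measure $\pi(x)\propto\exp(\sum_{i<j}J_{ij}x_ix_j)$, with $\beta=\max_i\sum_j|J_{ij}|$, we have $c\ge e^{-\beta}$ and $\delta\le e^\beta(e^\beta-1)$. For $\beta\le1/10$, Theorems 3.3 and 3.7 thus hold in every dimension with

$$\rho=2e^{-\beta}-10e^\beta(e^\beta-1)>0.$$

As $\beta\to0$, this tends to the optimal value $2$ of the uniform measure.

## References

[1] Ané, C. and Ledoux, M. (2000). On logarithmic Sobolev inequalities for continuous time random walks on graphs. *Probab. Theory Related Fields* **116** 573–602.

[2] Bakry, D. and Émery, M. (1985). Diffusions hypercontractives. *Lecture Notes in Math.* **1123** 177–206. Springer.

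[3] Bakry, D., Gentil, I. and Ledoux, M. (2014). *Analysis and Geometry of Markov Diffusion Operators*. Springer.

[4] Bakry, D. and Ledoux, M. (1996). Lévy–Gromov's isoperimetric inequality for an infinite dimensional diffusion generator. *Invent. Math.* **123** 259–281.

[5] Bobkov, S.G. (1997). An isoperimetric inequality on the discrete cube, and an elementary proof of the isoperimetric inequality in Gauss space. *Ann. Probab.* **25** 206–214.

[6] Bouleau, N. and Hirsch, F. (1991). *Dirichlet Forms and Analysis on Wiener Space*. de Gruyter.

[7] Caputo, P., Münch, F. and Salez, J. (2024). Entropy and curvature: beyond the Peres–Tetali conjecture. arXiv:2401.17148.

[8] Chen, M.-F. (2004). *From Markov Chains to Non-Equilibrium Particle Systems*, 2nd ed. World Scientific.

[9] Chen, Z., Chen, Z. and Zhang, X. (2026). Discrete isoperimetric inequalities via curvature. arXiv:2609.24687.

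[10] Diaconis, P. and Saloff-Coste, L. (1996). Logarithmic Sobolev inequalities for finite Markov chains. *Ann. Appl. Probab.* **6** 695–750.

[11] Erbar, M. and Maas, J. (2012). Ricci curvature of finite Markov chains via convexity of the entropy. *Arch. Ration. Mech. Anal.* **206** 997–1038.

[12] Furuta, T. (1989). Norm inequalities equivalent to Löwner–Heinz theorem. *Rev. Math. Phys.* **1** 135–137.

[13] Gross, L. (1975). Logarithmic Sobolev inequalities. *Amer. J. Math.* **97** 1061–1083.

[14] Joulin, A. (2007). Poisson-type deviation inequalities for curved continuous-time Markov chains. *Bernoulli* **13** 782–798.

[15] Kamtue, S., Liu, S., Münch, F. and Peyerimhoff, N. (2024). Entropic curvature not comparable to other curvatures – or is it? arXiv:2404.04581.

[16] Keller, M., Lenz, D. and Wojciechowski, R.K. (2021). *Graphs and Discrete Dirichlet Spaces*. Springer.

[17] Münch, F. (2023). Ollivier curvature, isoperimetry, concentration, and log-Sobolev inequality. arXiv:2309.06493.

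[18] Münch, F. (2025). A counterexample to a conjecture by Salez and Youssef. arXiv:2504.08055.

[19] Nelson, E. (1973). The free Markoff field. *J. Funct. Anal.* **12** 211–227.

[20] Rothaus, O.S. (1986). Hypercontractivity and the Bakry–Emery criterion for compact Lie groups. *J. Funct. Anal.* **65** 358–367.

[21] Salez, J. and Youssef, P. (2025). Intrinsic regularity in the discrete log-Sobolev inequality. arXiv:2503.02793.

[22] Weber, F. and Zacher, R. (2020). The entropy method under curvature-dimension conditions in the spirit of Bakry–Émery in the discrete setting of Markov chains. arXiv:2007.01264.

[23] Wu, L. (2000). A deviation inequality for non-reversible Markov processes. *Ann. Inst. H. Poincaré Probab. Statist.* **36** 435–445.
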